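\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}

\begin{document}

\title{Almost invariant vectors and the uniform structure of unit balls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a uniformly continuous retraction onto the unit ball of a normed space forces a stability property for almost invariant vectors, and that this property fails for subspaces of $\ell_1$ and for matrices with the operator norm. This settles two endpoint cases of the uniform classification of unit balls. There is an infinite-dimensional subspace of $\ell_1$ whose unit sphere is not uniformly homeomorphic to the Hilbert sphere. The unit ball of a separable $C^*$-algebra, or of a von Neumann algebra, is an absolute uniform retract if and only if the algebra is subhomogeneous. In particular, the balls of $\cK(\ell_2)$ and $\cB(\ell_2)$ are not uniformly homeomorphic to the ball of any commutative $C^*$-algebra.
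\end{abstract}

\tableofcontents

\section{Introduction and main results}

This paper has two parts. In the first, we bound from below the modulus of continuity of retractions onto certain finite-dimensional balls. The mechanism is a stability principle: given a good retraction, every vector whose orbit under a group of isometries spreads slowly is close to a vector that the generators barely move. In the second part, we apply these bounds to the classification of infinite-dimensional unit balls up to uniform homeomorphism.

\subsection{Retractions in finite dimensions}

Write $B_E$ for the closed unit ball of a Banach space $E$. If $\dim E<\infty$, we identify $B_E$ with a subset of the space $C(B_E)$ of real continuous functions through the isometry
\[
\iota(x)(z):=\|x-z\|\,.
\]
A \emph{retraction} is a map $R:C(B_E)\to B_E$ with $R\circ\iota=\mathrm{id}$. Its modulus of continuity is
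\[
\omega_R(t):=\sup\{\|R(F)-R(F')\|:\ \|F-F'\|_\infty\le t\}\,.
\]
We consider two families of spaces.

\medskip\noindent{\sc First case:}
For a real function $\mu$ on the cube $\{\pm1\}^n$, set $m_i(\mu):=\sum_g g_i\,\mu(g)$. Given $0<\eps\le 1/2$, let $E_{n,\eps}$ be the space of all such functions, with the norm
\begin{equation}\label{norm}
\|\mu\|:=\eps\sum_{g}|\mu(g)|+\frac{1-\eps}{n}\sum_{i=1}^n|m_i(\mu)|\,.
\end{equation}
It is isometric to a subspace of $\ell_1^N$, where $N=2^n+n$.

\begin{thm}\label{cube}
Every retraction $R$ onto the unit ball of $E_{n,\eps}$ satisfies
\begin{equation}\label{cubeineq}
\omega_R(2\eps)+\frac1{2\eps}\,\omega_R\Big(\frac2n\Big)\ \ge\ 1-\eps\,.
\end{equation}
\end{thm}

The scale $1/n$ is optimal. We show in Section \ref{positive} that for $n\ge3$ and every $\eps$ there is a retraction with $\omega_R(t)\le 8\sqrt{nt}$.

\medskip\noindent{\sc Second case:}
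Let $M_n$ be the space of real or complex $n\times n$ matrices with the operator norm.

\begin{thm}\label{matrix}
Let $k\ge3$, $L\ge1$ and $n\ge k^{2L+1}$ be integers. Every retraction $R$ onto the unit ball of $M_n$ satisfies
\begin{equation}\label{matrixineq}
2\,\omega_R\Big(\frac2{\sqrt k}\Big)+\sqrt k\;\omega_R\Big(\frac2L\Big)\ \ge\ 1\,.
\end{equation}
\end{thm}

Both theorems are proved in Section \ref{proofs}.

\begin{rem}
Averaging a nonlinear map over a group of isometries goes back to Lindenstrauss \cite{L} and Johnson and Lindenstrauss \cite{JL}. Renormings of the form $\eps\|\mu\|+\|Q\mu\|$ appear in Kalton's work on uniformly continuous sections of quotient maps \cite{K04,K11}. The matrix behind Theorem \ref{matrix} is a damped version of an operator on a tree which is used to construct non-unitarizable representations, see Pytlik and Szwarc \cite{PS} and Bo\.zejko and Fendler \cite{BF}. A related stability question, for exactly invariant vectors of infinite groups, is studied by Glasner and Monod \cite{GM}.
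\end{rem}

\subsection{Preliminaries on the uniform classification}

A \emph{uniform homeomorphism} is a bijection which is uniformly continuous together with its inverse. One between unit spheres extends by homogeneity to one between unit balls, so all the negative results below hold for spheres as well. For an account of the classification problem, see \cite[Chapter 9]{BL}.

Mazur \cite{M} proved that the sphere of $L_p[0,1]$, $1\le p<\infty$, is uniformly homeomorphic to the sphere of $\ell_2$. Odell and Schlumprecht \cite{OS} extended this to spaces with an unconditional basis and finite cotype, and Chaatit \cite{C} to separable lattices of finite cotype. The same holds for all infinite-dimensional closed subspaces of $L_p[0,1]$ when $1<p<\infty$, see \cite[Chapter 9]{BL}. Raynaud \cite{R02} extended Mazur's theorem to non-commutative $L_p$-spaces with $1\le p<\infty$. For instance, the Schatten class $S_p$ and the space $\ell_p$ have uniformly homeomorphic spheres.

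Each of the last two results leaves out one endpoint. To the best of our knowledge, the resulting questions have remained open.

\begin{itemize}
\item[(Q1)] Is the sphere of every infinite-dimensional closed subspace of $L_1[0,1]$, or of $\ell_1$, uniformly homeomorphic to the sphere of $\ell_2$?
\item[(Q2)] Are the balls of the algebras $\cK(\ell_2)$ of compact operators and $\cB(\ell_2)$ of bounded operators uniformly homeomorphic to those of $c_0$ and $\ell_\infty$, respectively?
\end{itemize}

The obstructions of Enflo \cite{E}, Raynaud \cite{R83} and Kalton \cite{K07} rule out uniform \emph{embeddings}, and no argument of that kind applies here. Indeed, in (Q1) each of the two balls embeds uniformly into the other, by Mazur's theorem and because every infinite-dimensional closed subspace of $L_1[0,1]$ contains some $\ell_p$ with $p\le2$ \cite{Al}. The same is true for $\cK(\ell_2)$ and $c_0$, by Aharoni's theorem \cite{A}, and for $\cB(\ell_2)$ and $\ell_\infty$, each of which contains the other isometrically. We use the following invariant instead.

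\begin{defin}
A complete metric space $Z$ is an \emph{absolute uniform retract} if every metric space containing $Z$ admits a uniformly continuous retraction onto $Z$. It is an \emph{absolute Lipschitz retract} if the retraction can always be chosen Lipschitz.
\end{defin}

\begin{exam}\label{known}
The following facts can be found in \cite{L} and \cite[Chapter 1]{BL}. The unit ball of a superreflexive space is an absolute uniform retract. The real spaces $L_\infty$, and $C(K)$ for $K$ compact and metrizable, are absolute Lipschitz retracts. The latter property passes to isomorphic Banach spaces, to finite direct sums and to Lipschitz retracts. In particular, it passes to complemented subspaces and to unit balls.
\end{exam}

The mere existence of balls which are not absolute uniform retracts is not new. Kalton \cite{K11} constructed a non-separable example, and the classical symmetrization arguments \cite{L,JL} produce separable ones from sums of $\ell_p$-spaces with $p\to\infty$. Our point is that this failure occurs in the spaces of (Q1) and (Q2).

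\subsection{Applications to unit balls}

Our first application answers (Q1) in the negative. By a theorem of Pisier \cite{P}, a Banach space has \emph{trivial type} if and only if it contains a $2$-isomorphic copy of $\ell_1^N$ for every $N$.

\begin{thm}\label{mainl1}
Every real Banach space of trivial type, and in particular $\ell_1$, contains a separable infinite-dimensional closed subspace $X$ such that $B_X$ is not an absolute uniform retract. The ball and the sphere of $X$ are not uniformly homeomorphic to those of a Hilbert space, nor to those of any superreflexive space.
\end{thm}

A Banach lattice of non-trivial type is superreflexive \cite[Section 1.f]{LT}. Together with Example \ref{known}, this gives the following characterization.

\begin{cor}
A Banach lattice is superreflexive if and only if the unit ball of each of its closed subspaces is an absolute uniform retract.
\end{cor}

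A $C^*$-algebra is \emph{subhomogeneous} if the dimensions of its irreducible representations have a finite upper bound. Our second application shows how far Lindenstrauss' theorem on $C(K)$ extends into the non-commutative setting.

\begin{thm}\label{mainC}
Let $A$ be a separable $C^*$-algebra or a von Neumann algebra. The following are equivalent:
\begin{enumerate}
\item $A$ is subhomogeneous;
\item $A$ is an absolute Lipschitz retract;
\item $B_A$ is an absolute uniform retract.
\end{enumerate}
The implication $3\Rightarrow1$ holds for every $C^*$-algebra.
\end{thm}

The proof also answers (Q2) in the negative.

\begin{cor}\label{invariant}
If two $C^*$-algebras have uniformly homeomorphic unit balls and one of them is subhomogeneous, then so is the other. In particular, neither $B_{\cK(\ell_2)}$ nor $B_{\cB(\ell_2)}$ is uniformly homeomorphic to the ball of a commutative $C^*$-algebra.
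\end{cor}

By Example \ref{known}, our invariant cannot distinguish between superreflexive spaces. We do not know what happens between that class and the class of Theorem \ref{mainl1}.

\begin{question}
Is the unit ball of every separable Banach space of non-trivial type an absolute uniform retract?
\end{question}

\section{Proofs for the cube and for matrices}\label{proofs}

Let $G$ be a finite group acting by linear isometries on a finite-dimensional normed space $E$. Fix a symmetric generating set $S\subset G$, and write $|g|$ for the word length. Both proofs rest on the following stability lemma, which we apply with $b$ much smaller than $a$.

\begin{lemma}\label{stability}
Let $a,b>0$, and assume that $x\in B_E$ satisfies
\begin{equation}\label{slow}
\|gx-x\|\le a+b|g|\qquad\text{for all }g\in G\,.
\end{equation}
Then for every retraction $R:C(B_E)\to B_E$ there is $y\in B_E$ such that
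\[
\|y-x\|\le\omega_R(a)\qquad\text{and}\qquad
\|sy-y\|\le\omega_R(b)\quad\text{for all }s\in S\,.
\]
\end{lemma}

\begin{proof}
The group acts isometrically on $C(B_E)$ by $(gF)(z):=F(g^{-1}z)$, and $g\,\iota(z)=\iota(gz)$. Set
\[
\bar R(F):=\frac1{\#G}\sum_{g\in G}g^{-1}R(gF)\,.
\]
Then $\bar R$ is a $G$-equivariant retraction, and $\omega_{\bar R}\le\omega_R$ by the triangle inequality.

Consider the continuous function
\[
F:=\min_{g\in G}\big(\iota(gx)+b|g|\big)\,.
\]
The term $g=1$ gives $F\le\iota(x)$. By \eqref{slow}, every term of the minimum is at least $\iota(x)-a$. Hence $\|F-\iota(x)\|_\infty\le a$. For $s\in S$ we have
\[
sF=\min_{g\in G}\big(\iota(gx)+b|s^{-1}g|\big)\,.
\]
Since $|s^{-1}g|$ and $|g|$ differ by at most $1$, we get $\|sF-F\|_\infty\le b$.

Put $y:=\bar R(F)$. As $\bar R(\iota(x))=x$ and $\bar R(sF)=sy$, both inequalities follow.
\end{proof}

\subsection{Case of the cube}

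\begin{proof}[Proof of Theorem \ref{cube}]
Regard $G=\{\pm1\}^n$ as a group, generated by the elements $s_1,\dots,s_n$, where $s_i$ has its only negative entry in position $i$. It acts on $E_{n,\eps}$ by translations, and
\begin{equation}\label{moments}
m_i(g\mu)=g_i\,m_i(\mu)\,.
\end{equation}
Thus the action preserves the norm \eqref{norm}.

Let $x$ be the indicator function of the identity element. Then $m_i(x)=1$ for all $i$, and $\|x\|=1$. For $g\ne1$,
\[
\|gx-x\|=2\eps+\frac{2(1-\eps)}n\,|g|\,.
\]
Lemma \ref{stability}, with $a=2\eps$ and $b=2/n$, gives $y$ such that $\|y-x\|\le\omega_R(2\eps)$ and $\|s_iy-y\|\le\omega_R(2/n)$ for all $i$.

The first of these bounds and the second term of \eqref{norm} yield
\begin{equation}\label{lower}
\frac{1-\eps}n\sum_{i=1}^n|m_i(y)|\ \ge\ 1-\eps-\omega_R(2\eps)\,.
\end{equation}
On the other hand, the first term of \eqref{norm} shows that $\eps|m_i(\mu)|\le\|\mu\|$ for every $\mu$. Taking $\mu=s_iy-y$ and using \eqref{moments}, we obtain
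\[
2\eps\,|m_i(y)|\le\omega_R(2/n)\qquad\text{for all }i\,.
\]
Substituting this into \eqref{lower} gives \eqref{cubeineq}.
\end{proof}

\subsection{Case of matrices}

\begin{proof}[Proof of Theorem \ref{matrix}]
There are three steps. In Step 1, we attach to each vertex of a tree an operator which depends only weakly on the vertex. In Step 2, we transfer it to a finite set, where it satisfies \eqref{slow}. In Step 3, we show that it is far from every matrix which almost commutes with the generators.

\medskip
{\sc Step 1:} Let $\Gamma$ be the free product of $k$ groups of order two, with generators $s_1,\dots,s_k$ and identity element $1$. Joining each $v$ to the elements $vs_i$ turns $\Gamma$ into a $k$-regular tree, on which $\Gamma$ acts by left multiplication. Write $d$ for the graph distance and $\{e_v\}$ for the standard basis of $\ell_2(\Gamma)$.

We will use the following observation. Suppose that an operator $W$ sends $e_v$ to $c_ve_{p(v)}$ for $v$ in a finite set $D$, and vanishes on the other basis vectors. If $|c_v|\le c$ and $p$ is at most $m$-to-one on $D$, then $WW^*$ is diagonal with entries at most $mc^2$. Hence
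\begin{equation}\label{obs}
\|W\|\le c\sqrt m\,.
\end{equation}

For vertices $v\ne o$, let $p_o(v)$ be the neighbour of $v$ on the path to $o$. Put $\varphi(j):=\max\{0,\,1-(j-1)/L\}$ for $j\ge1$, and define
\[
T_o\,e_o:=0\,,\qquad T_o\,e_v:=\varphi\big(d(o,v)\big)\,e_{p_o(v)}\quad\text{for }v\ne o\,.
\]
The non-zero entries of $T_o$ have both indices in the ball of radius $L$ around $o$, and $\|T_o\|\le\sqrt k$ by \eqref{obs}. We claim that
\begin{equation}\label{roots}
\|T_o-T_{o'}\|\le 2+\frac{\sqrt k}{L}\,d(o,o')\,.
\end{equation}

Let $P$ be the orthogonal projection onto the span of the vectors $e_v$ with $v$ on the path $[o,o']$. The maps $p_o$ and $p_{o'}$ are injective on this path, wherever they are defined. So $\|T_oP\|\le1$ and $\|T_{o'}P\|\le1$.

If $v$ is not on the path, then $p_o(v)=p_{o'}(v)$, and the coefficients $\varphi(d(o,v))$ and $\varphi(d(o',v))$ differ by at most $d(o,o')/L$. By \eqref{obs},
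\[
\|(T_o-T_{o'})(I-P)\|\le\sqrt k\,d(o,o')/L\,.
\]
This proves \eqref{roots}.

\medskip
{\sc Step 2:} Let $\Omega\subset\Gamma$ be the ball of radius $2L$ around $1$. For $v\in\Omega$, set $\sigma(s_i)v:=s_iv$ if $s_iv\in\Omega$, and $\sigma(s_i)v:=v$ otherwise. Each $\sigma(s_i)$ is an involution of $\Omega$, so $\sigma$ extends to an action of $\Gamma$.

We have $\#\Omega\le k^{2L+1}\le n$. After adding $n-\#\Omega$ fixed points, we may regard $G:=\sigma(\Gamma)$ as a finite group of $n\times n$ permutation matrices, generated by $S:=\{\sigma(s_i)\}$. It acts isometrically on $M_n$ by conjugation. For $d(1,w)\le L$, we regard $T_w$ as an element of $M_n$.

If $d(1,w)\le L$ and $d(1,v)\le L$, then applying the letters of $w$ to $v$ one at a time never leads out of $\Omega$. Thus $\sigma(w)v=wv$, and therefore
\[
\sigma(w)\,T_1\,\sigma(w)^{-1}=T_w\qquad\text{whenever }d(1,w)\le L\,.
\]

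Put $x:=T_1/\sqrt k$, so that $\|x\|\le1$. Then
\begin{equation}\label{orbit}
\|gxg^{-1}-x\|\le\frac2{\sqrt k}+\frac2L\,|g|\qquad\text{for all }g\in G\,.
\end{equation}
Indeed, for $|g|\le L$ we write $g=\sigma(w)$ with $d(1,w)=|g|$ and apply \eqref{roots}. For $|g|>L$, the right-hand side exceeds $2$.

\medskip
{\sc Step 3:} For $z\in M_n$, write $z_{uv}:=\langle ze_v,e_u\rangle$. Define a linear functional by
\[
\Lambda(z):=\frac1{\sqrt k}\sum_{i=1}^k\big(z_{1s_i}-z_{s_i1}\big)
=\langle z\xi,e_1\rangle-\langle ze_1,\xi\rangle\,,
\qquad \xi:=\frac1{\sqrt k}\sum_{i=1}^ke_{s_i}\,.
\]
Since $\xi$ is a unit vector, $|\Lambda(z)|\le2\|z\|$. Since $x\xi=e_1$ and $xe_1=0$, we have $\Lambda(x)=1$.

The involution $\sigma(s_i)$ exchanges the vertices $1$ and $s_i$. Thus $z_{1s_i}-z_{s_i1}$ is an entry of the matrix $z-\sigma(s_i)z\sigma(s_i)$, and
\[
|\Lambda(z)|\le\sqrt k\,\max_{s\in S}\|szs^{-1}-z\|\,.
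\]

Let $y$ be given by Lemma \ref{stability} and \eqref{orbit}, with $a=2/\sqrt k$ and $b=2/L$. Then
\[
1=\Lambda(x)\le|\Lambda(x-y)|+|\Lambda(y)|\le2\,\omega_R(2/\sqrt k)+\sqrt k\,\omega_R(2/L)\,,
\]
which is \eqref{matrixineq}.
\end{proof}

\subsection{An upper bound}\label{positive}

The next estimate is a variant of the classical construction of retractions by Chebyshev centres, see \cite{L,BL}.

\begin{prop}\label{upper}
Let $E$ be a subspace of $\ell_1^N$ with $N\ge3$, and let $(Y,d)$ be a metric space containing $B_E$. There is a retraction $R:Y\to B_E$ with
\[
\|R(y)-R(y')\|_1\le 8\sqrt{d(y,y')\log N}\qquad\text{for all }y,y'\in Y\,.
\]
\end{prop}

For $n\ge3$ we have $\log(2^n+n)\le n$, which gives the bound stated after Theorem \ref{cube}.

\begin{proof}
Put $\kappa:=1/\log N$ and $p:=1+\kappa\in(1,2)$. Then $\|z\|_p\le\|z\|_1\le e\|z\|_p$. By \cite{BCL},
\[
\Big\|\frac{z+z'}2\Big\|_p^2\le\frac{\|z\|_p^2+\|z'\|_p^2}2-\frac\kappa4\|z-z'\|_p^2\,.
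\]
The same midpoint inequality therefore holds for each of the continuous functions
\[
\Phi_y(z):=\sup_{x\in B_E}\big(\|z-x\|_p^2-\min\{d(y,x),2\}^2\big)\,,\qquad y\in Y\,.
\]
So $\Phi_y$ has a unique minimum point $R(y)$ in $B_E$, and
\begin{equation}\label{convex}
\Phi_y(z)-\Phi_y(R(y))\ge\frac\kappa2\,\|z-R(y)\|_p^2\qquad\text{for all }z\in B_E\,.
\end{equation}

If $y\in B_E$, then $\Phi_y(y)=0$ and $\Phi_y(z)\ge\|z-y\|_p^2$, so $R(y)=y$. Finally, $|\Phi_y-\Phi_{y'}|\le4d(y,y')$. Adding \eqref{convex} for the pairs $(y,R(y'))$ and $(y',R(y))$ gives
\[
\kappa\,\|R(y)-R(y')\|_p^2\le8\,d(y,y')\,.
\]
The result follows, since $e\sqrt8<8$.
\end{proof}

\section{Non-equivalence of unit balls}

\subsection{General setting}

A family of maps is \emph{equi-uniformly continuous} if their moduli of continuity are bounded by a single function $\omega$ with $\omega(t)\to0$ as $t\to0$.

We say that a family of Banach spaces $\{E_j\}$ \emph{factors through} a metric space $Z$ if there are equi-uniformly continuous maps
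\[
\alpha_j:B_{E_j}\to Z\,,\qquad\beta_j:Z\to B_{E_j}\,,\qquad\beta_j\circ\alpha_j=\mathrm{id}\,.
\]
This property depends only on the uniform homeomorphism class of $Z$.

It holds for $Z=B_X$ whenever there are linear maps
\begin{equation}\label{linear}
u_j:E_j\to X,\quad v_j:X\to E_j,\quad v_ju_j=\mathrm{id},\quad \|u_j\|\le1,\quad \sup_j\|v_j\|<\infty\,.
\end{equation}
Indeed, take $\alpha_j=u_j$, and let $\beta_j$ be $v_j$ followed by the radial retraction onto $B_{E_j}$, which is $2$-Lipschitz.

\begin{lemma}\label{transfer}
Assume that $\{E_j\}$ factors through an absolute uniform retract $Z$. Then for any metric spaces $Y_j\supset B_{E_j}$, there are equi-uniformly continuous retractions $Y_j\to B_{E_j}$.
\end{lemma}

\begin{proof}
Embed $Z$ isometrically into some $\ell_\infty(I)$, and fix a uniformly continuous retraction $\rho:\ell_\infty(I)\to Z$. Let $\omega$ be the supremum of the moduli of continuity of the maps $\alpha_j$. Since the balls are convex, $\omega$ is subadditive, and hence finite.

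Apply McShane's formula in each coordinate $i\in I$:
\[
\tilde\alpha_j(y)_i:=\inf_{x\in B_{E_j}}\big(\alpha_j(x)_i+\omega(d(x,y))\big)\,.
\]
This extends $\alpha_j$ to a map $Y_j\to\ell_\infty(I)$ with modulus of continuity at most $\omega$. The required retractions are $\beta_j\circ\rho\circ\tilde\alpha_j$.
\end{proof}

\begin{prop}\label{obstruction}
Neither of the countable families $\{E_{n,1/m}\}_{n\ge1,\,m\ge2}$ and $\{M_n\}_{n\ge1}$ factors through an absolute uniform retract.
\end{prop}

\begin{proof}
Otherwise, by Lemma \ref{transfer}, inequality \eqref{cubeineq} or \eqref{matrixineq} would hold for the whole family with $\omega_R$ replaced by one function $\omega$ tending to $0$ at $0$.

In the first case, fix $m$ with $\omega(2/m)<1/2$ and let $n\to\infty$. In the second case, fix $k$ with $\omega(2/\sqrt k)<1/2$ and let $L\to\infty$, with $n=k^{2L+1}$. Both give a contradiction.
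\end{proof}

\subsection{Proof of Theorem \ref{mainl1}}

Enumerate the spaces $E_{n,1/m}$ as $E_1,E_2,\dots$. It is enough to find a separable closed subspace $X$ which satisfies \eqref{linear}. Proposition \ref{obstruction} then shows that $B_X$ is not uniformly homeomorphic to any absolute uniform retract, and Example \ref{known} gives the last assertion of the theorem.

\medskip\noindent{\sc Case of $\ell_1$:}
Take $X:=\big(\bigoplus_jE_j\big)_{\ell_1}$. It is isometric to a closed subspace of $\ell_1$, and the coordinate inclusions and projections satisfy \eqref{linear}.

\medskip\noindent{\sc General case:}
Let $Y$ have trivial type. Then so does every closed subspace of finite codimension. Each such subspace therefore contains a $2$-isomorphic copy of every $E_j$.

We use Mazur's construction of basic sequences. Choose such a copy $F_1\subset Y$ of $E_1$. Given $F_1,\dots,F_j$, choose finitely many functionals $f$ of norm one on $Y$ such that
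\[
\|z\|\le(1+2^{-j})\max_f|f(z)|\qquad\text{for all }z\in F_1+\dots+F_j\,.
\]
Let $F_{j+1}$ be a $2$-isomorphic copy of $E_{j+1}$ in the intersection of their kernels. Then
\[
\|z\|\le(1+2^{-j})\|z+z'\|\qquad\text{for }z\in F_1+\dots+F_j\text{ and }z'\in F_{j+1}\,.
\]

Let $X$ be the closed span of all the $F_j$. The natural projections of $X$ onto $F_1+\dots+F_j$ have norm at most $\prod_{i\ge1}(1+2^{-i})\le e$. Hence those onto $F_j$ have norm at most $2e$, and \eqref{linear} follows.\qed

\subsection{Proof of Theorem \ref{mainC} and Corollary \ref{invariant}}

We use the lifting theorem of Choi and Effros \cite{CE}: a surjective $*$-homomorphism onto a separable nuclear $C^*$-algebra has a completely positive contractive linear section. Subhomogeneous algebras are nuclear. Moreover, a $C^*$-algebra has all its irreducible representations of dimension at most $d$ if and only if it embeds into a product of copies of $M_d$. In particular, subhomogeneity passes to subalgebras. See \cite[IV.1.4]{B} for subhomogeneous algebras.

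\begin{proof}[Proof of Theorem \ref{mainC}]
$3\Rightarrow1$. Let $A$ be any $C^*$-algebra which is not subhomogeneous. Given $n$, choose an irreducible representation $\pi$ on a Hilbert space of dimension at least $n$. Let $P$ be the orthogonal projection onto a subspace $V$ of dimension $n$, and define
\[
v_n:A\to\mathrm{End}(V)\cong M_n\,,\qquad v_n(a):=P\pi(a)|_V\,.
\]
This is a linear contraction. Its restriction to the $C^*$-subalgebra $D:=\{a:\pi(a)P=P\pi(a)\}$ is a $*$-homomorphism.

By Kadison's transitivity theorem, every self-adjoint operator on $V$ equals $\pi(a)|_V$ for some self-adjoint $a\in A$. Such an $a$ lies in $D$, so $v_n(D)=M_n$. The lifting theorem gives a linear contraction $u_n:M_n\to A$ with $v_nu_n=\mathrm{id}$.

Thus $\{M_n\}$ factors through $B_A$. By Proposition \ref{obstruction}, $B_A$ is not an absolute uniform retract.

\medskip
$1\Rightarrow2$. A subhomogeneous von Neumann algebra is a finite sum of matrix algebras over commutative von Neumann algebras. As a real Banach space it is isomorphic to an $L_\infty$-space, and Example \ref{known} applies.

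Let now $A$ be separable. We argue by induction on the largest dimension $d$ of an irreducible representation, starting from $A=0$. Let $J$ be the intersection of the kernels of the irreducible representations of dimension less than $d$, with $J=A$ if there are none. All irreducible representations of $J$ have dimension $d$, and those of $A/J$ have smaller dimension. By the lifting theorem, $A$ is isomorphic to $J\oplus A/J$ as a Banach space. It therefore remains to treat $J$.

Let $\Sigma$ be the space of irreducible representations of $J$ on $\mathbb C^d$, with the topology of pointwise convergence. It is locally compact and second countable. By the structure theorem for homogeneous $C^*$-algebras \cite{F,TT}, $J$ is the algebra of $U(d)$-equivariant functions in $C_0(\Sigma,M_d)$. Averaging over $U(d)$ shows that $J$ is complemented in $C_0(\Sigma,M_d)$.

The latter space is isomorphic to a complemented subspace of a finite sum of copies of the real space $C(K)$, where $K=\Sigma\cup\{\infty\}$ is compact and metrizable. By Example \ref{known}, $J$ is an absolute Lipschitz retract.

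\medskip
$2\Rightarrow3$. The ball $B_A$ is a Lipschitz retract of $A$, so Example \ref{known} applies again.
\end{proof}

\begin{proof}[Proof of Corollary \ref{invariant}]
Suppose that $h:B_A\to B_{A'}$ is a uniform homeomorphism, where $A'$ is subhomogeneous and $A$ is not. Let $u_n$ and $v_n$ be as in the previous proof.

The sets $h(u_n(B_{M_n}))$ are compact, so they all lie in one separable $C^*$-subalgebra $A_0\subset A'$. This algebra is subhomogeneous, and $B_{A_0}$ is an absolute uniform retract by Theorem \ref{mainC}. But the maps $h\circ u_n$ and $v_n\circ h^{-1}$ factor the family $\{M_n\}$ through $B_{A_0}$. This contradicts Proposition \ref{obstruction}.
\end{proof}

\end{document}
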